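\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\newcommand{\chiv}{\vec\chi}
\newcommand{\alphav}{\vec\alpha}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathop{\mathbb E}}
\newcommand{\Gap}{\mathsf{Gap}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\bP}{\mathbf P}
\newcommand{\bi}{\mathbf i}

\title{Hardness of Coloring Tournaments:\\ Deterministic Reductions and the Optimal Trade-off}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chalermsook, Gahlawat, Klingelhoefer, Newman and Tang proved that, unless $\NP=\mathsf{RP}$, one cannot efficiently tell an $n$-vertex tournament with dichromatic number at most $n^\epsilon$ from one with no acyclic set larger than $n^\epsilon$. We show that this problem is $\NP$-hard under deterministic reductions. We then lower the number of colors from $n^\epsilon$ to $2^{(\log n)^\epsilon}$, by a deterministic quasi-polynomial reduction.

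More generally, consider telling $2^{(\log n)^a}$-colorable tournaments from those with no acyclic set larger than $2^{(\log n)^b}$. We prove that this is hard under randomized quasi-polynomial reductions whenever $a+b>1$, and solvable in quasi-polynomial time whenever $a+b<1$. The hardness results also hold for undirected graphs.
\end{abstract}

\section{Introduction}

A set of vertices of a digraph $D$ is \emph{acyclic} if it induces no directed cycle. We write $\alphav(D)$ for the largest size of an acyclic set. The \emph{dichromatic number} $\chiv(D)$ is the least number of acyclic sets that cover $V(D)$. If the edges of a graph $G$ are replaced by digons, these parameters become $\alpha(G)$ and $\chi(G)$, so both are hard to approximate. This argument says nothing about tournaments, which have no digons.

Feder, Hell and Subi~\cite{FHS} proved hardness of approximation within $n^{1/2-\epsilon}$ for digraphs without digons, and Klingelhoefer and Newman~\cite{KN} extended it to tournaments. Chalermsook, Gahlawat, Klingelhoefer, Newman and Tang~\cite{CGKNT} reached $n^{1-\epsilon}$ with a randomized graph product. Their main theorem says that, unless $\NP=\mathsf{RP}$, no polynomial-time algorithm separates tournaments with $\chiv\le n^\epsilon$ from tournaments with $\alphav\le n^\epsilon$.

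For graphs, the same gap is $\NP$-hard by the work of H\aa stad~\cite{Has}, Feige and Kilian~\cite{FK} and Zuckerman~\cite{Zuc}. Larger gaps are known under quasi-polynomial reductions. Khot~\cite{Kho} obtained the factor $n/2^{(\log n)^{1-\gamma}}$ for some $\gamma>0$, and Zuckerman~\cite{Zuc} derandomized this. Khot and Ponnuswami~\cite{KP} obtained $n/2^{(\log n)^{3/4+\epsilon}}$ with a randomized reduction. These proofs use the graph test of Samorodnitsky and Trevisan~\cite{ST00}, in which $f$ free bits give soundness $2^{-O(f^2)}$. That test does not give a polynomial gap with fewer than $2^{\Omega(\sqrt{\log n})}$ colors. At the other extreme, recent preprints~\cite{FMW,OAI} prove hardness for $3$-colorable graphs, where the gap is an arbitrarily large constant.

\subsection{Our Results}

We first weaken the hypothesis of~\cite{CGKNT} to $\mathsf P\neq\NP$. The proof is short and needs no graph product.

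\begin{theorem}\label{thm:np}
For every $\epsilon\in(0,1/2)$, it is $\NP$-hard, under deterministic polynomial-time reductions, to distinguish $n$-vertex tournaments with $\chiv\le n^\epsilon$ from those with $\alphav\le n^\epsilon$.
\end{theorem}

Our main concern is how far the two bounds $n^\epsilon$ can be lowered. Logarithms are in base $2$. For $a,b\in(0,1)$, let $\Gap(a,b)$ be the problem of distinguishing the following cases, for a tournament $T$ on a large number $n$ of vertices:
\begin{itemize}
\item (Completeness:) $\chiv(T)\le 2^{(\log n)^a}$.
\item (Soundness:) $\alphav(T)\le 2^{(\log n)^b}$.
\end{itemize}
Brute force solves $\Gap(a,b)$ in time $2^{n^{o(1)}}$. It is therefore not $\NP$-hard under polynomial-time reductions unless $\NP$ has subexponential algorithms, and we allow quasi-polynomial time, meaning $2^{(\log N)^{O(1)}}$ on inputs of size $N$.

\begin{theorem}\label{thm:main}
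There is an absolute constant $c_0$ such that the following hold for all $a,b\in(0,1)$.
\begin{enumerate}
\item[(i)] If $a>c_0(1-b)$, then $\Gap(a,b)$ is $\NP$-hard under deterministic quasi-polynomial reductions.
\item[(ii)] If $a+b>1$, then $\Gap(a,b)$ is $\NP$-hard under randomized quasi-polynomial reductions.
\end{enumerate}
Both statements also hold for graphs, with $\chi$ and $\alpha$ in place of $\chiv$ and $\alphav$.
\end{theorem}

Taking $a=\epsilon$ and $b$ close to $1$ in (i) gives the following.

\begin{corollary}
Fix $\epsilon\in(0,1)$. Unless $\NP\subseteq\mathsf{DTIME}(2^{(\log N)^{O(1)}})$, no polynomial-time algorithm distinguishes tournaments with $\chiv\le 2^{(\log n)^\epsilon}$ from tournaments with $\alphav\le n^\epsilon$. In particular, none colors $2^{(\log n)^\epsilon}$-colorable tournaments with fewer than $n^{1-\epsilon}$ colors.
\end{corollary}

The diagonal $a=b$ of (ii) gives the factor $n/2^{(\log n)^{1/2+\epsilon}}$ for all four parameters. The exponent $1/2$ is that of the integrality gaps of Feige~\cite{Fei} and Tulsiani~\cite{Tul}. In Section~\ref{sec:alg} we show that the whole range in (ii) is optimal, apart from its boundary.

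\begin{theorem}\label{thm:easy}
If $a+b<1$, then $\Gap(a,b)$ can be solved in deterministic quasi-polynomial time.
\end{theorem}

\section{Hardness Results}

\paragraph{High-level overview:} We first pass from graphs to tournaments without adding vertices. The remaining task is to build a probabilistically checkable proof with soundness $2^{-L}$, about $L^\epsilon$ free bits, and about $L^{1+\epsilon}$ random bits.

We use a $d$-dimensional hypergraph test on Hadamard codes, which makes $f^d$ queries with $df$ free bits. Such tests are controlled by Gowers norms, and low-degree polynomials are the known obstacle to their soundness~\cite{ST06,Sam}. To remove this obstacle we build an outer linear game with two properties. In the soundness case, its only good labeling is \emph{zero}. Moreover, this stays true when both players are shown $d$ random points. (Shared advice of this kind also appears in~\cite{KMS}.)

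A large Fourier coefficient of a derivative of the proof gives a labeling for this game, so it must be almost zero. This lets us lower the order of the Gowers norm one step at a time, following Peluse's degree-lowering method~\cite{Pel}. No inverse theorem is needed.

\subsection{From Graphs to Tournaments}

Part (i) of the next lemma uses the comparability argument for backedge graphs from~\cite{NSS}. Part (ii) is a first-moment argument of the kind used by Erd\H os and Neumann-Lara~\cite{Erd}.

\begin{lemma}\label{lem:transfer}
Let $G$ be an $n$-vertex graph. Each of the following takes polynomial time, and each tournament $T$ produced has vertex set $V(G)$ and satisfies $\chiv(T)\le\chi(G)$.
\begin{enumerate}
\item[(i)] Given an integer $k$, we can deterministically either certify $\chi(G)>k$ or produce $T$ with $\alphav(T)\le k\,\alpha(G)$.
\item[(ii)] We can produce a random $T$ with $\alphav(T)\le(4\log n+1)\alpha(G)$ with probability at least $1-2/n$.
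\end{enumerate}
\end{lemma}

\begin{proof}
Order $V(G)$ and direct all non-edges forward. However the edges are directed, independent sets of $G$ are then acyclic.

(i) The Lov\'asz number satisfies $\omega(G)\le\vartheta(\overline G)\le\chi(G)$, and we can compute it to within $1/3$ in polynomial time~\cite{GLS}. So we certify either $\chi(G)>k$ or $\omega(G)\le k$. In the second case, direct all edges backward. An acyclic set $S$ in a tournament is transitive, so the backward arcs inside $S$ form a partial order. Its chains are cliques of $G$ and its antichains are independent in $G$. Hence $|S|\le k\,\alpha(G)$.

(ii) Direct the edges independently at random. A sequence of $j$ vertices spanning at least $2j\log n$ edges is a topological order with probability at most $n^{-2j}$. By a union bound, with probability at least $1-2/n$ every acyclic set has average degree below $4\log n$ in $G$. Now apply Tur\'an's theorem.
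\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:np}]
It is $\NP$-hard to distinguish graphs with $\chi\le n^{\epsilon/2}$ from graphs with $\alpha\le n^{\epsilon/2}$~\cite{FK,Zuc}. Apply Lemma~\ref{lem:transfer}(i) with $k=\lfloor n^{\epsilon/2}\rfloor$. If it certifies $\chi(G)>k$, output a fixed instance of the soundness case.
\end{proof}

\subsection{Main Reduction Lemma}

We reduce from the $\NP$-complete problem of deciding whether $N$ quadratic equations in $N$ variables over $\F_2$ have a solution. Throughout, $N$ is large in terms of all constants.

\begin{lemma}\label{lem:pcp}
Fix an integer $d\ge3$. From such a system one can compute, in deterministic quasi-polynomial time, an integer $f$ with $\log N\le f\le(\log N)^{O(1)}$ and a test of the following form. Let $R=f^{d+2}$. A \emph{proof} has at most $2^R$ bits. For each $\rho\in\{0,1\}^R$, the test reads $f^d$ distinct bits of the proof and adds a known bit to each, obtaining \emph{answers} $a_\bi\in\F_2$ for $\bi\in[f]^d$.

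For $\sigma\in\F_2^{d\times f}$, say that the proof \emph{matches} $(\rho,\sigma)$ if $a_\bi=\sum_{j=1}^d\sigma_{j,i_j}$ for all $\bi$.
\begin{itemize}
\item (Completeness:) If the system is satisfiable, there is a distribution on proofs under which each pair $(\rho,\sigma)$ is matched with probability at least $2^{-df-1}$.
\item (Soundness:) Otherwise, every proof matches a pair $(\rho,\sigma)$ for at most a $2^{-f^d/2}$ fraction of the strings $\rho$.
\end{itemize}
\end{lemma}

We first derive Theorem~\ref{thm:main}. We use the graph of~\cite{FGLSS}, thinned by sampling as in~\cite{Zuc96} or by the following disperser.

\begin{theorem}[Zuckerman~\cite{Zuc}]\label{thm:disp}
There is an integer $c\geq 1$ with the following property. For $n_0\in\mathbb N$ and $\delta,\mu\in(0,1/2)$ with $\log(1/\mu)\le\delta^cn_0$, there is a polynomial-time computable map $\mathrm{Dis}:\{0,1\}^{n_0}\times[K]\to\{0,1\}^{m_0}$ with $m_0\ge\delta^cn_0$ and $K=O(\delta^{-c}n_0/\log(1/\mu))$, such that $|\mathrm{Dis}(X\times[K])|\ge\mu2^{m_0}$ whenever $|X|\ge2^{\delta n_0}$.
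\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider $K$ separate proofs. A tuple $((\rho_1,\sigma_1),\dots,(\rho_K,\sigma_K))$ prescribes the bits that the $i$th proof must have in order to match $(\rho_i,\sigma_i)$. Given a list of $n$ tuples, let $G$ be the graph on this list in which two tuples are adjacent if they prescribe some bit differently. A set of tuples is independent exactly when one $K$-tuple of proofs matches all of them.

In the completeness case, $K$ independent random proofs match each vertex with probability at least $2^{-(df+1)K}$. So, whatever the list is,
\begin{equation}\label{eq:chi}
\chi(G)\le k:=2^{(df+1)K}\lceil1+\ln n\rceil .
\end{equation}
It remains to choose the list. Let $e$ be a large integer.

(i) Let $c_0=2c+1$, $g=\lfloor(1-b)e\rfloor+2$ and $d=e-2-cg$. For large $e$ we have $(2c+1)g+4\le ae$, and so $d\ge3$. Apply Theorem~\ref{thm:disp} with $n_0=f^e$, $\delta=f^{-g}$ and $\mu=2^{-f^d/4}$. Then $m_0\ge R$ and $K=O(f^{2cg+2})$. List one tuple for each $x\in\{0,1\}^{n_0}$ and each $\sigma_1,\dots,\sigma_K$, where $\rho_i$ consists of the first $R$ bits of $\mathrm{Dis}(x,i)$. Then $f^e\le\log n\le2f^e$ and $\log k=O(f^{2cg+3})\le(\log n)^a$.

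In the soundness case, fix $K$ proofs. The strings $\rho$ for which one of them matches some $(\rho,\sigma)$ have density at most $K2^{-f^d/2}<\mu$. Hence fewer than $2^{\delta n_0}$ strings $x$ occur in matched vertices, and
\[
\log(k\,\alpha(G))\le f^{e-g}+O(f^{2cg+3})=O(f^{e-g})\le(\log n)^b .
\]
Now apply Lemma~\ref{lem:transfer}(i), as in the proof of Theorem~\ref{thm:np}.

(ii) Let $d=\lfloor be\rfloor-3$, $K=f^{e-d}$ and $n=2^{\lfloor f^e/2\rfloor}$. List $n$ independent uniformly random tuples. For large $e$ we have $e-d+1<ae$, so \eqref{eq:chi} gives $\log k\le(\log n)^a$.

In the soundness case, $K$ fixed proofs match each vertex with probability at most $2^{-Kf^d/2}\le1/n$. They therefore match $s=2K2^R$ or more vertices with probability at most $1/s!\le2^{-s}$. There are at most $2^{s/2}$ choices of proofs. So with high probability $\log\alpha(G)=O(f^{d+2})$, where $d+2\le be-1$. Now apply Lemma~\ref{lem:transfer}(ii).
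\end{proof}

\subsection{Proof of Lemma~\ref{lem:pcp}}

Fix $d$. Let $\F$ be a field of characteristic $2$ and size $q\in[N,2N)$. Let $\eta=(\log N)^{-C}$, where the constant $C$ is chosen at the very end.

\subsubsection{A Code with Local Checks}

We start from the hardness of the minimum distance problem. The rank argument below is due to Bhattiprolu, Guruswami, Lee and Ren~\cite{BGLR}. We add affine terms so that the light codeword can be randomized. Tensoring followed by a sum-check~\cite{LFKN} was used for a similar purpose in~\cite{KP}.

\begin{lemma}\label{lem:code}
In deterministic quasi-polynomial time one can construct a linear code $\mathcal C\subseteq\F^{\{0,1\}^m}$, with $m\le\log^2N$, that has the following properties. Let $I=\{1\}\times\{0,1\}^{m-1}$.
\begin{itemize}
\item If the system is satisfiable, there is a random $c\in\mathcal C$ with $c_0=1$ and $\Pr[c_h\ne0]\le\eta$ for each $h\in I$.
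\item Otherwise, every nonzero $c\in\mathcal C$ is nonzero on at least a third of $I$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider symmetric matrices $X$ over $\F_2$, indexed by $0,\dots,N$, that satisfy $X_{ii}=X_{0i}$ and the linearized equations. Linearizing replaces $x_ix_j$, $x_i$ and $1$ by $X_{ij}$, $X_{0i}$ and $X_{00}$. Such a matrix has rank one exactly when it equals $\hat x\hat x^{\top}$, where $\hat x=(1,x)$ and $x$ is a solution. Let $\mathcal M$ be the space of functions
\[
(u,v)\mapsto u^\top Xv+\alpha\cdot u+\beta\cdot v+\gamma
\]
with $X$ as above and $\alpha,\beta,\gamma$ arbitrary. Let $\lambda:\mathcal M\to\F_2$ be the functional $X_{00}$. We evaluate these functions on $B\times B$, where $B\subseteq\F_2^{N+1}$ is an explicit $\frac1{24}$-biased multiset whose size is a power of two and polynomial in $N$~\cite{AGHP}.

Suppose there is no solution. If $X\neq0$, then $X$ has rank at least two, so the bias of the function on $B\times B$ is at most $\Pr_u[X^\top u=\beta]+\frac1{24}\le\frac14+\frac2{24}=\frac13$. If $X=0$, the function is constant or has bias at most $\frac1{24}$. So every nonzero element of $\mathcal M$ has relative weight at least $\frac13$.

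If $x$ is a solution, take $(u\cdot\hat x+z)(v\cdot\hat x+z')$ for random bits $z,z'$. This element has $\lambda=1$, and each of its values is nonzero with probability $\frac14$.

Let $r=\lceil\log_{4/3}(1/\eta)\rceil$ and pass to $\mathcal M^{\otimes r}\otimes\F$, with evaluation functionals $e_j$ for $j\in J=(B\times B)^r$. Relative distance is multiplicative under tensor products and unchanged by extending scalars. So in the unsatisfiable case every nonzero element has relative weight at least $3^{-r}$. In the satisfiable case, the product of $r$ independent elements as above has $\lambda^{\otimes r}=1$, and each $e_j$ is nonzero with probability $4^{-r}$.

Identify $J$ with a finite field, fix distinct $\iota_1,\dots,\iota_{3^r}\in J$, and identify $I$ with $J\times J\times\F$. The coordinate $(j,j',z)\in I$ of a codeword is $\sum_{l=1}^{3^r} z^le_{j+j'\iota_l}$. All coordinates outside $I$ equal $\lambda^{\otimes r}$. Then $m=O(r\log N)\le\log^2N$, and completeness follows from $3^r4^{-r}\le\eta$.

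For soundness, the indices $j+j'\iota_l$ are uniform and pairwise independent. By the second moment method, some term of the sum has a nonzero coefficient with probability at least $\frac12$. The sum is then nonzero for all but $3^r\le q/3$ values of $z$.
\end{proof}

A \emph{table} is a map $\bP=(P,S_0,\dots,S_m):\F^{2m}\to\F^{m+2}$ whose components have degree at most $3m$. A \emph{check} is a homogeneous linear equation in the values of a table at three or fewer points.

\begin{lemma}\label{lem:checks}
There is an explicit distribution on checks with the following properties. If the system is satisfiable, there is a random table with $P(0)=1$ that violates each fixed check with probability at most $\eta$. Otherwise, every nonzero table violates a random check with probability $\Omega(1/m)$.
\end{lemma}

\begin{proof}
Let $H(y,x)$, for $y,x\in\F^m$, be the multilinear extension of a $2^m\times2^m$ matrix with kernel $\mathcal C$. Write $x^{i,0}$ and $x^{i,1}$ for $x$ with its $i$th entry set to $0$ and to $1$. Consider the following identities, for $i\in[m]$:
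\begin{gather*}
P(y,x)=P(0,x),\qquad P(y,x)=(1-x_i)P(y,x^{i,0})+x_iP(y,x^{i,1}),\\
S_m=HP,\qquad S_{i-1}(y,x)=S_i(y,x^{i,0})+S_i(y,x^{i,1}),\qquad S_0=0 .
\end{gather*}
They say that $P$ is the multilinear extension of a word $c$, that the $S_i$ are the partial sums of $HP$, and that $c\in\mathcal C$. So the tables satisfying all of them correspond linearly and bijectively to the codewords.

With probability $\frac12$, check a random identity at a random point. (Repeat some identities so that their number is a power of two.) Otherwise check $P(0,h)=0$ for a random $h\in I$. A false identity has degree at most $5m$, so it fails at half of the points or more. Both claims now follow from Lemma~\ref{lem:code}.
\end{proof}

\subsubsection{A Game with Advice}

Let $U$ consist of a random check and $d+2$ uniformly random vectors in $\F^{2m}$. Let $\Sigma_U$ be the linear span of these vectors and the points of the check. The \emph{labels} of $U$ are the maps $\xi:\Sigma_U\to\F^{m+2}$ of degree at most $3m$ that satisfy the check. They form a vector space $L_U$, which we regard as a space over $\F_2$. Given $U$, let $V=(p_0,\dots,p_d)$ consist of independent uniform points of $\Sigma_U$. We call $(p_1,\dots,p_d)$ the \emph{advice}.

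In the \emph{game}, the first player sees $U$ and the advice, and returns $\xi\in L_U$. The second sees $V$ and returns $\zeta\in\F^{m+2}$. They \emph{agree} if $\xi(p_0)=\zeta$.

Fix a power $\ell$ of $\lceil\log N\rceil$, depending only on $d$, that exceeds $m^3$, the number of random bits used for $(U,V)$, and the bit lengths of all questions and labels. Note that $\ell$ does not depend on $C$.

We use the low-degree test of~\cite{ALMSS} in the following form. There is an absolute constant $C_0$ such that, if $q\ge C_0\kappa^3$, the distance of any $g:\F^{2m}\to\F$ from the polynomials of degree at most $\kappa$ is at most $C_0$ times the average distance of $z\mapsto g(x+zy)$ from the univariate polynomials of degree at most $\kappa$. The average is over uniform $x,y$.

\begin{lemma}\label{lem:game}
If the system is unsatisfiable, then all strategies satisfy
\[
\Pr[\xi\ne0]\le\ell\,\big(\Pr[\xi(p_0)\ne\zeta]+1/q\big).
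\]
\end{lemma}

\begin{proof}
We may assume the strategies are deterministic. Let $\tau=\Pr[\xi(p_0)\ne\zeta]$. Draw one more point $p_{d+1}$ of $\Sigma_U$, and view the $d+2$ points as random combinations of the generators of $\Sigma_U$. The square matrix of coefficients of the $d+2$ random generators is invertible with probability at least $1-2/q$. So, up to statistical distance $2/q$, the points are uniform in $\F^{2m}$ and independent of each other and of the check.

For each value $A$ of the advice, the second strategy is a function $\zeta_A$ of $p_0$. On the line $z\mapsto p_0+zp_{d+1}$, its expected distance from $\xi$ is $\tau$. Apply the low-degree test to each of the $m+2$ components. We obtain tables $\bP_A$ whose expected distance from $\zeta_A$ is $O(m)(\tau+1/q)$. Distinct maps of degree at most $3m$ on $\Sigma_U$ differ at half of the points or more. Therefore
\[
\tau':=\Pr[\xi\ne\bP_A|_{\Sigma_U}]=O(m)(\tau+1/q).
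\]
Since $\xi$ satisfies the check, $\bP_A$ violates an independent random check with probability at most $\tau'+2/q$. Lemma~\ref{lem:checks} gives $\Pr[\bP_A\ne0]=O(m)(\tau'+2/q)$. Finally, $\Pr[\xi\ne0]\le\tau'+\Pr[\bP_A\ne0]$.
\end{proof}

Now play $w\le2^{\ell-1}$ independent copies of the game, called \emph{blocks}. For $\xi=(\xi_1,\dots,\xi_w)$, let $|\xi|$ be the number of nonzero $\xi_t$. We use the parallel repetition theorem~\cite{Raz,Hol}: a game with value at most $1-\gamma$ and $\kappa$-bit answers has $\nu$-fold value at most $\exp(-\Omega(\gamma^3\nu/\kappa))$.

In Lemmas~\ref{lem:rep}--\ref{lem:cube} the system is unsatisfiable, and $A$ and $B$ are positive integers that do not depend on $N$, $w$ or $C$.

\begin{lemma}\label{lem:rep}
For every $A$ there is $B$ such that the following holds if $w\ge\ell^B$. For all strategies, the probability that the players agree in every block and $|\xi|\ge w/\ell^A$ is at most $2^{-w/\ell^B}$.
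\end{lemma}

\begin{proof}
Let $\epsilon=\ell^{-A}$ and $s=\ell^{A+1}$. Define a game on $s$ blocks, which is won if the players agree in all blocks and some $\xi_t$ is nonzero. Let its value be $1-\gamma$. Apply Lemma~\ref{lem:game} to each block, treating the other questions as shared randomness. This gives $1-\gamma\le s\ell(\gamma+1/q)$, so $\gamma\ge1/(4s\ell)$.

Let $p$ be the probability in the statement. Choose $\nu=\lfloor\epsilon w/(2s)\rfloor$ disjoint random groups of $s$ blocks, one after another. If $|\xi|\ge\epsilon w$, at least $\epsilon w/2$ nonzero blocks remain unchosen throughout. So each group contains a nonzero block with conditional probability at least $1-(1-\epsilon/2)^s\ge1-\exp(-\ell/2)$. By supplying the unchosen blocks from shared randomness, the players obtain a strategy for $\nu$ copies of the new game. Hence
\[
p\,\big(1-\exp(-\ell/2)\big)^\nu\le\exp\big(-\Omega(\gamma^3\nu/(s\ell))\big).
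\]
Since $\gamma^3/(s\ell)=\ell^{-O(A)}$ is much larger than $\exp(-\ell/2)$, the lemma follows.
\end{proof}

\subsubsection{Degree Lowering}

Fix an $\F_2$-linear map $\theta:\F\to\F_2$ with $\theta(1)=1$. In one block, define the $\F_2$-linear map
\[
\pi(\xi)=\big(\theta(\xi(0)_1),\,\xi(p_0),\dots,\xi(p_d)\big)\in L:=\F_2\times(\F^{m+2})^{d+1},
\]
where $\xi(0)_1$ is the $P$-component of $\xi(0)$. Let $\varphi:L^*\to L_U^*$ be its dual.

In this subsection $U$ and $V$ denote $w$-tuples of questions, and $\pi$ and $\varphi$ act blockwise. Put $X_U=\bigoplus_tL_{U_t}^*$ and $Y=(L^*)^w$. The characters of $X_U$ are $\chi_\xi(x)=(-1)^{\langle\xi,x\rangle}$, indexed by tuples of labels. A function $G$ on $Y$ is \emph{folded} if, in each block, flipping the coefficient of the factor $\F_2$ of $L$ changes the sign of $G$.

Consider families of functions $G_V:Y\to[-1,1]$ and $F_{U,\omega}:X_U\to[-1,1]$, for $\omega\in\F_2^j\setminus\{0\}$. Define
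\[
\Phi_j(G,F)=\E_{U,V}\ \E_{y\in Y,\ h\in X_U^j}\ G_V(y)\prod_{\omega\ne0}F_{U,\omega}(\varphi y+\omega\cdot h).
\]
Our aim is to show that $\Phi_d$ is exponentially small when $G$ is folded.

Write $\Delta_hF(x)=F(x)F(x+h)$. Let $\Gamma_j(F)=\E_{x,h}\Delta_{h_1}\cdots\Delta_{h_j}F(x)$ be the $2^j$th power of the Gowers norm. We use the standard consequence of $j$ applications of Cauchy--Schwarz. If $Z_1,\dots,Z_j$ are independent, $|b_i|\le1$, and $b_i$ does not depend on $Z_i$, then
\begin{equation}\label{eq:box}
\Big|\E K(Z)\prod_ib_i(Z)\Big|^{2^j}\le\E\prod_{\omega\in\{0,1\}^j}K(Z_1^{\omega_1},\dots,Z_j^{\omega_j}),
\end{equation}
where $Z_i^0$ and $Z_i^1$ are independent copies of $Z_i$.

For $j=2$, write $F_1,F_2,F_3$ for the three functions in any order. Fourier expansion gives
\begin{equation}\label{eq:fourier}
\E_{y,h}G(y)\prod_{\omega\neq0}F_\omega(\varphi y+\omega\cdot h)=\sum_\xi\widehat G(\pi\xi)\widehat F_1(\xi)\widehat F_2(\xi)\widehat F_3(\xi).
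\end{equation}
By Cauchy--Schwarz and Parseval, the terms with $\xi$ in a set $\mathcal B$ contribute at most
\begin{equation}\label{eq:part}
\Big(\sum_{\xi\in\mathcal B}\widehat G(\pi\xi)^2\,\widehat F_1(\xi)^2\Big)^{1/2}
\end{equation}
in absolute value.

\begin{lemma}\label{lem:lower}
Let $3\le j\le d$. For every $A$ there is $B$ such that the following holds if $w\ge\ell^B$. If $|\Phi_j(G,F)|\ge2^{-w/\ell^B}$, then $\E_U\Gamma_{j-1}(F_{U,\omega^*})\ge2^{-w/\ell^A}$ for every $\omega^*\ne0$.
\end{lemma}

\begin{proof}
An invertible linear change of $h_1,\dots,h_j$ lets us assume that $\omega^*$ is the last unit vector.

\emph{Step 1: differentiating along the advice.} For $i\le j-2$, let $g_i\in Y$ be uniform among the functionals that read only the $p_i$-component of each block. Substitute $y+\sum_ig_i$ for $y$, and $h_i+\varphi g_i$ for $h_i$ when $i\le j-2$. Since we are in characteristic $2$, a factor with $\omega_i=1$ does not depend on $g_i$. We remove all these factors by \eqref{eq:box} and Jensen's inequality. Only $G$ and the three factors with $\omega_1=\dots=\omega_{j-2}=0$ remain. By \eqref{eq:fourier},
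\begin{equation}\label{eq:derived}
|\Phi_j(G,F)|^{2^{j-2}}\le\E_{U,V,g}\sum_\xi\widehat{G'}(\pi\xi)\widehat{F'_1}(\xi)\widehat{F'_2}(\xi)\widehat{F'_3}(\xi).
\end{equation}
Here $G'=\Delta_{g_1}\cdots\Delta_{g_{j-2}}G_V$ and $F_1'=\Delta_{\varphi g_1}\cdots\Delta_{\varphi g_{j-2}}F_{U,\omega^*}$. The functions $F_2',F_3'$ are the same derivatives of the other two factors. Let $\epsilon=\ell^{-A-2d}$. Call $\xi$ \emph{dense} if $|\xi|\ge\epsilon w$, and \emph{sparse} otherwise.

\emph{Step 2: dense labels.} The function $F_1'$ depends only on $U$, the advice and $g$. The function $G'$ depends only on $V$ and $g$. Treat $g$ as shared randomness. The first player returns $\xi$ with probability $\widehat{F_1'}(\xi)^2$. The second draws $\zeta\in L^w$ with probability $\widehat{G'}(\zeta)^2$ and returns its $p_0$-components. Any leftover probability is assigned arbitrarily. They agree in every block if $\zeta=\pi\xi$. By Lemma~\ref{lem:rep} and \eqref{eq:part}, dense labels contribute at most $2^{-w/(2\ell^{B_1})}$ to \eqref{eq:derived}, where $B_1$ depends only on $A$ and $d$.

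\emph{Step 3: sparse labels.} Fix $U$ and write $F=F_{U,\omega^*}$. The directions $\varphi g_i$ are independent and have a common distribution $\mu$, with
\[
0\le\widehat\mu(\xi):=\E\chi_\xi(\varphi g_i)=\prod_t\Pr_{p\in\Sigma_{U_t}}[\xi_t(p)=0]\le2^{-|\xi|}.
\]
For $1\le i\le j-1$, let $Q_i=\E\Delta_{k_1}\cdots\Delta_{k_{j-1}}F(x)$, where $i$ of the directions are uniform and the others are drawn from $\mu$. In particular $Q_{j-1}=\Gamma_{j-1}(F)$.

Let $F'$ be the derivative of $F$ in $j-2\ge1$ independent directions, each uniform or drawn from $\mu$. Put $a_\xi=\E\widehat{F'}(\xi)^2$. Then
\[
a_\xi=\E_h\Big[\chi_\xi(h)\,\E_{F',x}\Delta_hF'(x)\Big].
\]
For each $h$ the inner expectation is nonnegative. Indeed, derivatives commute, and $\E_{k,x}\Delta_kW(x)=\sum_\xi\widehat\mu(\xi)\widehat W(\xi)^2\ge0$ for every real $W$ when $k\sim\mu$, and likewise when $k$ is uniform. Hence $a_\xi\le a_0$ for all $\xi$.

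When all $j-2$ directions come from $\mu$, this says $\E\widehat{F_1'}(\xi)^2\le Q_1$. When $i\ge1$ of them are uniform, we have $a_0=Q_{i+1}$ and $\sum_\xi a_\xi\le1$, so H\"older's inequality gives
\[
Q_i=\sum_\xi\widehat\mu(\xi)a_\xi\le\Big(Q_{i+1}\sum_\xi2^{-2\ell|\xi|}\Big)^{1/(2\ell)}\le(2Q_{i+1})^{1/(2\ell)}.
\]
The last step uses $\sum_\xi2^{-2\ell|\xi|}\le(1+2^{-\ell})^w\le2$. Iterating, and using $(2\ell)^{j-2}\le\ell^{2d-4}$, we get $Q_1\le2\,\Gamma_{j-1}(F)^{1/\ell^{2d-4}}$.

There are at most $(w2^\ell)^{\epsilon w}\le2^{2\ell\epsilon w}$ sparse labels. Suppose that $\E_U\Gamma_{j-1}(F_{U,\omega^*})<2^{-w/\ell^A}$. By \eqref{eq:part} and concavity, sparse labels contribute at most
\[
\Big(2\cdot2^{2w/\ell^{A+2d-1}}\cdot2^{-w/\ell^{A+2d-4}}\Big)^{1/2}
\]
to \eqref{eq:derived}. Together with Step 2, this gives $|\Phi_j(G,F)|<2^{-w/\ell^B}$ once $B$ is large in terms of $A$ and $d$, and $w\ge\ell^B$.
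\end{proof}

The next proof replaces functions by dual functions, a device called stashing in~\cite{Man}. It then merges a product of dual functions, as in~\cite{GT}.

\begin{lemma}\label{lem:cube}
For each $2\le j\le d$ there is $A_j$ such that $|\Phi_j(G,F)|<2^{-w/\ell^{A_j}}$ whenever $w\ge\ell^{A_j}$ and every $G_V$ is folded.
\end{lemma}

\begin{proof}
Let $j=2$. Folding forces $\widehat{G_V}(\pi\xi)=0$ unless $\theta(\xi_t(0)_1)=1$ for all $t$, in which case $|\xi|=w$. So all terms of \eqref{eq:fourier} are bounded by the argument of Step 2 above, with no derivatives taken.

Let $j\ge3$. For $W:X_U\to[-1,1]$, define the \emph{dual function}
\[
\mathcal DW(x)=\E_{k\in X_U^{j-1}}\prod_{\nu\in\F_2^{j-1}\setminus\{0\}}W(x+\nu\cdot k).
\]
It takes values in $[-1,1]$ and satisfies $\E_xW(x)\mathcal DW(x)=\Gamma_{j-1}(W)$.

Fix $\omega\ne0$. The point $x=\varphi y+\omega\cdot h$ is uniform given $U$. Let $W_{U,\omega}(x)$ be the conditional expectation, given $U$ and $x$, of the product of all factors of $\Phi_j$ other than $F_{U,\omega}$. Then
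\[
\Phi_j=\E_{U,x}F_{U,\omega}(x)W_{U,\omega}(x).
\]
Given $A$, take $B$ from Lemma~\ref{lem:lower}, and suppose $|\Phi_j|\ge2^{-w/\ell^{B+1}}$. Replacing $F_{U,\omega}$ by $W_{U,\omega}$ makes the value $\E W_{U,\omega}^2\ge\Phi_j^2\ge2^{-w/\ell^B}$. So Lemma~\ref{lem:lower} gives $\E_U\Gamma_{j-1}(W_{U,\omega})\ge2^{-w/\ell^A}$. This last quantity is exactly the value of $\Phi_j$ when $F_{U,\omega}$ is replaced by $\mathcal DW_{U,\omega}$.

Make this replacement for each of the $2^j-1$ indices $\omega$ in turn. Choose the exponents backward from $A_{j-1}$, which determines $A_j$. If the lemma fails for this $A_j$, we arrive at
\[
2^{-w/\ell^{A_{j-1}}}\le\E_{U,V,y}\,G_V(y)\E_{h,(k^\omega)}\prod_{\omega\ne0}\prod_{\nu\ne0}W_{U,\omega}(\varphi y+\omega\cdot h+\nu\cdot k^\omega).
\]
Add one common uniform $k\in X_U^{j-1}$ to every $k^\omega$. This does not change the expectation. For each $U$, fix $h$ and the $k^\omega$ so as to maximize the expectation conditional on $U$. Put
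\[
F'_{U,\nu}(x)=\prod_{\omega\ne0}W_{U,\omega}(x+\omega\cdot h+\nu\cdot k^\omega).
\]
Then $\Phi_{j-1}(G,F')\ge2^{-w/\ell^{A_{j-1}}}$ with the same folded $G$. This contradicts the induction hypothesis.
\end{proof}

\subsubsection{Completing the Proof: The Hypergraph Test}

Let $A=A_d+1$, $f=\ell^{A+2}$ and $w=f^d\ell^A$. Choose $C$ so that $\eta\le1/(2w)$.

The test draws $(U_t,V_t)$ for $t\in[w]$. For each $j\in[d]$, $i\in[f]$ and $t\in[w]$, it then tosses a fair coin.
\begin{itemize}
\item On heads, it draws $y^j_{i,t}\in L^*$ uniformly and sets $x^j_{i,t}=\varphi y^j_{i,t}$.
\item On tails, it draws $x^j_{i,t}\in L_{U_t}^*$ uniformly.
\end{itemize}
Let $Z^j_i$ denote the coins and vectors with indices $j,i$, over all blocks.

The proof has a separate part for each $\bi\in[f]^d$. The query to that part has one entry for each block $t$. If the $d$ coins $(j,i_j,t)$ all show heads, the entry is $(V_t,\sum_jy^j_{i_j,t})$. Otherwise it is $(U_t,\sum_jx^j_{i_j,t})$. In entries of the first kind, the coefficient of the factor $\F_2$ is left out of the query and is added to the bit that is read. The result is $a_\bi$.

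Both the number of random bits and the length of a query are $O(dfw\ell)$, which is at most $f^{d+2}$.

\paragraph{Completeness.} Draw a table $\bP$ as in Lemma~\ref{lem:checks}, and draw $s\in\F_2^{d\times f}$ uniformly. (Randomizing the proof in order to obtain a coloring is due to~\cite{FK}.) Label $V$ by $(1,\bP(p_0),\dots,\bP(p_d))$. Label $U$ by $\bP|_{\Sigma_U}$ if this satisfies the check, and by $0$ otherwise. Define the proof so that $a_\bi$ equals $\sum_js_{j,i_j}$ plus the sum, over the blocks, of the queried functional applied to the label.

Fix $\rho$. With probability at least $\frac12$, the table satisfies all $w$ checks. The label of each $V_t$ is then $\pi\xi_t$, where $\xi_t$ is the label of $U_t$. So
\[
a_\bi=\sum_j\Big(s_{j,i_j}+\sum_t\langle\xi_t,x^j_{i_j,t}\rangle\Big)\qquad\text{for all }\bi .
\]
The array of bracketed terms is uniform in $\F_2^{d\times f}$. Hence each $(\rho,\sigma)$ is matched with probability at least $2^{-df-1}$.

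\paragraph{Soundness.} Fix a proof and a nonempty set $\mathcal H\subseteq[f]^d$. Let $\beta=\E\prod_{\bi\in\mathcal H}(-1)^{a_\bi}$, and pick one $\bi\in\mathcal H$. Condition on all the questions and on all $Z^j_i$ with $i\ne i_j$. Every factor other than the $\bi$th does not depend on at least one of $Z^1_{i_1},\dots,Z^d_{i_d}$. By \eqref{eq:box} and Jensen's inequality,
\[
|\beta|^{2^d}\le\E\prod_{\omega\in\{0,1\}^d}(-1)^{a_\bi(Z^{1,\omega_1},\dots,Z^{d,\omega_d})},
\]
where $Z^{j,0}$ and $Z^{j,1}$ are copies of $Z^j_{i_j}$ that are independent given the questions.

Call a block \emph{good} if its coin shows heads in every $Z^{j,0}$ and tails in every $Z^{j,1}$. Blocks are good independently, each with probability $4^{-d}$. Except with probability $\exp(-4^{-d}w/8)$, there are at least $w'=\lfloor4^{-d}w/2\rfloor$ good blocks. In that case, fix all coins, and fix all questions and vectors outside $w'$ of the good blocks.

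On those $w'$ blocks put $y=\sum_jy^{j,0}$ and $h_j=x^{j,1}+\varphi y^{j,0}$. These vectors are uniform and independent. The factor with $\omega=0$ is a folded function of $y$ that depends on $V$ and not on $U$. Every other factor is a function of $\varphi y+\omega\cdot h$ that depends on $U$ and not on $V$. The conditional expectation is therefore of the form $\Phi_d$, and Lemma~\ref{lem:cube} gives
\[
|\beta|^{2^d}\le\exp(-4^{-d}w/8)+2^{-w'/\ell^{A_d}} .
\]
Since $w/\ell^{A_d}=\ell f^d$, it follows that $|\beta|\le2^{-f^d}$.

By Fourier inversion, the answers equal any prescribed array with probability at most $2^{1-f^d}$. A union bound over $\sigma$ gives $2^{df+1-f^d}\le2^{-f^d/2}$. This proves Lemma~\ref{lem:pcp}. \qed

\section{An Approximation Algorithm}\label{sec:alg}

Theorem~\ref{thm:easy} follows from the next result, with $k=\lfloor2^{(\log n)^a}\rfloor$ and $s=\lfloor2^{(\log n)^b}\rfloor+1$.

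\begin{theorem}\label{thm:alg}
There is a constant $C_1$ such that the following holds for all integers $k,s\ge2$ with $\log n\ge C_1\log k\log s$. Given an $n$-vertex tournament with $\alphav\ge n/k$, one can find an acyclic set of size $s$ in deterministic time $n^{O(\log k)}$.
\end{theorem}

We repeatedly condition a solution of the Lasserre relaxation, a method used for coloring in~\cite{Chl}. A \emph{level-$L$ solution} is a vector $(y_S)_{|S|\le2L}$ such that $y_\emptyset=1$, $y_S=0$ whenever $S$ contains a directed triangle, and $(y_{S\cup S'})_{|S|,|S'|\le L}$ is positive semidefinite. Then $0\le y_v\le1$. If $y_u>0$, \emph{conditioning on $u$} gives the level-$(L-1)$ solution $y_{S\cup\{u\}}/y_u$. This multiplies $y_v$ by $1+M(u,v)$, where
\[
M(u,v)=\frac{y_{\{u,v\}}}{y_uy_v}-1 .
\]
The matrix $M$ is a rescaled Schur complement of the moment matrix, so it is positive semidefinite. The following lemma turns negative correlation into positive correlation. It adapts the unbalancing argument of Kelley and Meka~\cite{KM}.

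\begin{lemma}\label{lem:unb}
Let $r$ be odd, let $\beta>0$, and let $X$ be a set on which $y_v>0$. Suppose that $M\le-\beta$ on at least a $2^{1-r}$ fraction of $X^2$. Then there are $u\in X$ and an integer $j\ge0$ such that $M(u,v)\ge2^{j-1}\beta$ for at least a $2^{-(j+1)(r+1)}$ fraction of the vertices $v\in X$.
\end{lemma}

\begin{proof}
By the Schur product theorem, $\E_{u,v}M(u,v)^r\ge0$. So some $u$ has $\E_v\max(M(u,v),0)^r\ge2^{1-r}\beta^r$. If no $j$ works for this $u$, that expectation is less than
\[
(\beta/2)^r+\sum_{j\ge0}2^{-(j+1)(r+1)}(2^j\beta)^r=2^{1-r}\beta^r,
\]
which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Let $L=14\lceil\log4k\rceil+4$, and compute a level-$L$ solution with $\sum_vy_v\ge n/(2k)$. The ellipsoid method gives an exactly feasible one in time $n^{O(L)}$. Indeed, after deleting the rows and columns of non-acyclic sets, the uniform distribution on acyclic sets of size at most $2L$ is strictly feasible.

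We maintain a set $X$ and a number $\theta$ with $y_v\ge\theta$ on $X$. Initially $\theta=1/(4k)$ and $X=\{v:y_v\ge\theta\}$, so $|X|\ge n/(4k)$. Let $p=s^{-3}$, and let $r$ be the least odd integer with $2^{1-r}\le p/4$. While at least a $p$ fraction of the triples in $X^3$ induce directed triangles, perform one of the following rounds.

\emph{Case 1: $M\le-\frac14$ on at least a $p/4$ fraction of $X^2$.} Apply Lemma~\ref{lem:unb} with $\beta=\frac14$. Condition on $u$ and keep the vertices $v$ that the lemma provides.

\emph{Case 2: otherwise.} At least a $p/2$ fraction of the triples $(u,v,v')$ are then directed triangles with $M(u,v),M(u,v')>-\frac14$. Fix $u$ for which this holds for at least a $p/2$ fraction of the pairs $(v,v')$. Keep the vertices with $M(u,v)>-\frac14$, which form at least a $2^{-r}$ fraction of $X$, and condition on $u$. Now $y_v\ge\frac34\theta$, and the new matrix $M$ equals $-1$ on at least a $p/2$ fraction of the remaining pairs. Apply Lemma~\ref{lem:unb} with $\beta=1$, and condition and restrict once more.

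We have $\frac34(1+2^{j-1})\ge1+2^{j-3}\ge2^{(j+1)/7}$. So in either case we may multiply $\theta$ by $2^{(j+1)/7}$, while $|X|$ shrinks by a factor of at most $2^{2(j+1)(r+1)}$. As $\theta\le1$, the numbers $j+1$ sum to at most $7\log4k$ over all rounds. Hence $L$ levels suffice, and at the end
\[
|X|\ge n\,(4k)^{-14(r+1)-1}\ge s^2,
\]
provided $C_1$ is large.

Finally, draw $s$ independent uniform vertices from $X$. The expected number of repeated pairs and directed triangles among them is at most $\binom s2s^{-2}+\binom s3p<1$. The method of conditional expectations finds a choice with neither, and this is an acyclic set of size $s$.
\end{proof}

\section{Conclusions and Open Questions}

Unless $\NP$ has randomized quasi-polynomial algorithms, the line $a+b=1$ separates the easy cases of $\Gap(a,b)$ from the hard ones. We have not settled the line itself, and our deterministic reduction covers only part of the hard side.

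\begin{question}
Does Theorem~\ref{thm:main}(i) hold with $c_0=1$?
\end{question}

Lemma~\ref{lem:pcp} is already deterministic. For graphs, the only loss is the factor $\delta^{-c}$ in Theorem~\ref{thm:disp}, so explicit dispersers with nearly optimal dependence on $\delta$ would suffice.

Theorem~\ref{thm:alg} shows that a hard gap with soundness $n^\epsilon$ needs at least $2^{\Omega(1/\epsilon)}$ colors. This is far below our $2^{(\log n)^\epsilon}$.

\begin{question}
Is it hard to distinguish tournaments with $\chiv\le(\log n)^{O(1)}$ from those with $\alphav\le n^\epsilon$?
\end{question}

\end{document}
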